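\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\sh}{\operatorname{sh}}

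\title[Splitting away from small primes]{Hamiltonian fibrations split away from small primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,\omega)$ be a closed symplectic manifold of dimension $2n$. We prove that every Hamiltonian fibration with fiber $M$, over any finite complex, splits additively in every complex-oriented cohomology theory in which $(n+1)!$ is invertible. This condition is sharp. We also show that a single nonzero integer, depending only on $n$, annihilates the obstruction to extending integral classes from the fiber. The rational case is the c-splitting conjecture of Lalonde--McDuff. As an application, we extend the Blanchard--Deligne degeneration theorem over simply connected bases to all characteristics $p>n+1$. The proof combines the global Kuranishi charts of Abouzaid--McLean--Smith with a localization theorem for the $K$-theory of free loop spaces.
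\end{abstract}

\maketitle

\section{Introduction}

In \cite{LM}, Lalonde and McDuff studied the extent to which the group of Hamiltonian diffeomorphisms behaves like a compact Lie group. Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n>0$, and let $M\to P\to B$ be a Hamiltonian fibration, that is, a bundle with structure group $\Ham(M,\omega)$. They asked whether the restriction map
\begin{equation}
H^*(P;\Q)\to H^*(M;\Q)
\end{equation}
is always surjective. This has become known as the c-splitting conjecture. It says that $M$ is equivariantly formal over $\Q$ for the whole group $\Ham(M,\omega)$, as it is for compact connected subgroups by the work of Atiyah--Bott and Kirwan \cite{AB,Kirwan}. Over special bases, much more is known:

\begin{thm}[\cite{AMS} for $\CP^1$, \cite{BP} in general]\label{thm:known}
Let $B$ be a product of complex Grassmannians. Then $\E^*(P)\cong \E^*(M\times B)$ as $\E^*(B)$-modules, for every complex-oriented cohomology theory $\E^*$.
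\end{thm}

With integral coefficients, such a splitting cannot hold over every base. When the structure group is a compact connected Lie group, the failure is confined to the torsion primes of the group \cite{PT}, and for the flag manifold it is measured by Grothendieck's torsion index \cite{Grothendieck}. One may therefore ask whether $\Ham(M,\omega)$ has finitely many torsion primes and a finite torsion index in this sense. Our main result is that it does, and that both are bounded in terms of the dimension of $M$ alone:

\begin{thm}\label{thm:main}
Let $M\to P\to B$ be a Hamiltonian fibration over a finite connected CW complex, where $\dim M=2n$.
\begin{enumerate}
\item Let $\E^*$ be a complex-oriented cohomology theory in which $(n+1)!$ is invertible. Then there is an isomorphism of $\E^*(B)$-modules
\begin{equation}
\E^*(P)\cong \E^*(M\times B),
\end{equation}
which commutes with restriction to the fiber and identifies the two Leray spectral sequences.
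\item There is a positive integer $t(n)$, depending only on $n$ and with all prime factors at most $n+1$, which annihilates the cokernel of $H^*(P;\Z)\to H^*(M;\Z)$.
\end{enumerate}
\end{thm}

For ordinary cohomology with field coefficients, no finiteness is required of the base:

\begin{thm}\label{thm:field}
Let $\mathbf{k}$ be a field of characteristic zero or of characteristic $p>n+1$. Then $M$ is equivariantly formal over $\mathbf{k}$ for the group $\Ham(M,\omega)$. In other words, for every Hamiltonian fibration $M\to P\to B$ over a CW complex there is an isomorphism of $H^*(B;\mathbf{k})$-modules
\begin{equation}
H^*(P;\mathbf{k})\cong H^*(M;\mathbf{k})\otimes_{\mathbf{k}} H^*(B;\mathbf{k}).
\end{equation}
\end{thm}

\begin{example}\label{ex:sharp}
The condition on the primes is sharp for every $n$. Let $p\le n+1$, and map $B=S^2\cup_p e^3$ to $BPU(p)$ by a generator of $\pi_2(BPU(p))=\Z/p$. In the associated $\CP^{p-1}$-bundle, the differential $d_3$ sends the hyperplane class to the Brauer class of the bundle, which generates $H^3(B;\Z)\cong H^3(B;\F_p)$. So the hyperplane class does not extend modulo $p$. Multiplying the fiber by $\CP^{n+1-p}$ gives an example in dimension $2n$.
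\end{example}

\begin{rem}
To our knowledge, the strongest earlier results besides Theorem \ref{thm:known} are the following.
\begin{itemize}
\item Over $\Q$, splitting was proved for $B=S^2$ in \cite{LMP,McDuff}. It was extended in \cite{LM} to coadjoint orbits, complexes of dimension at most three and some other bases; see also \cite{Hyvrier}. Over an arbitrary base it was known for special fibers, for instance those satisfying the hard Lefschetz theorem \cite{Blanchard}; see also \cite{LM,Haller}.
\item Bai--Pomerleano--Xu \cite{BPX} proved splitting over every field when $B$ is a smooth stably rational projective variety. They also treated monotone symplectic bases in characteristics not dividing a genus zero Gromov--Witten invariant with two point insertions.
\item Pomerleano--Teleman \cite{PT} proved equivariant formality in complex cobordism for compact connected groups, away from their torsion primes.
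\end{itemize}
Each of these restricts the base, the fiber or the structure group. In return, the last two, like Theorem \ref{thm:known}, can apply at primes $p\le n+1$.
\end{rem}

We record two applications. The first concerns groups which need not be connected.

\begin{cor}\label{cor:groups}
Let $G\subset \Ham(M,\omega)$ be a compact Lie group, possibly finite. Then $M$ is equivariantly formal for $G$ over every $\Z[1/(n+1)!]$-algebra. If $G\cong(\Z/p)^k$ with $p>n+1$, then $\dim H^*(M^G;\F_p)=\dim H^*(M;\F_p)$.
\end{cor}

The second concerns the degeneration theorem of Blanchard and Deligne \cite{Blanchard,Deligne}. Their argument inverts the determinants of the Lefschetz operators, whose prime factors are not bounded in terms of the dimension.

\begin{cor}\label{cor:deligne}
Let $P\to B$ be a smooth projective morphism of complex varieties with connected fibers of complex dimension $n$, where $B$ is simply connected. Then its Leray spectral sequence degenerates over every $\Z[1/(n+1)!]$-algebra.
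\end{cor}

We deduce Theorem \ref{thm:main} from a study of complex $K$-theory. In Section \ref{sec:chains}, we use holomorphic curves to transport $K$-theory classes of the fiber along families of chains of spheres in $B$. As in \cite[\S 3]{AMS}, we compare with one member of the family over which the fibration is trivial, so no gluing formula is needed. We encode the outcome in an $S^1$-equivariant fibration over the free loop space $LB$, which stands in for the family of Floer homology groups.

Section \ref{sec:loops} is purely topological. Its main tool is a $K$-theoretic analogue, with local coefficients, of Goodwillie's theorem \cite{Goodwillie} that the localized rational $S^1$-equivariant homology of $LB$ depends only on $\pi_1(B)$. We formulate it using the power maps of $LB$, as in \cite{BHM}. The free part of $\pi_2(B)$ is handled by a topological version of the shift operators of equivariant Floer theory (cf. \cite{Teleman}).

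In Section \ref{sec:splitting}, the torsion in $\pi_2(B)$ produces twists by Brauer classes, much as in the $K$-theory of twisted flag varieties \cite{Panin}. Adams operations permute these twists in orbits of length at most $n$, and this is the source of the bound $n+1$. Finally, characteristic classes carry the splitting from $K$-theory to complex cobordism.

\section{Chains of spheres}\label{sec:chains}

Let $K$ be the periodic complex $K$-theory spectrum. In this section and the next, we fix a prime $p$ and an integer $r\ge1$, and set $\Lambda=K/p^r$. The homotopy groups of $\Lambda$ are finite, so
\begin{equation}\label{eq:BC}
\Lambda^*(Y)=\operatorname{Hom}(\Lambda'_*(Y),\Q/\Z),
\end{equation}
where $\Lambda'$ is the Brown--Comenetz dual of $\Lambda$. Thus a map of spaces is surjective on $\Lambda^*$ exactly when it is injective on the homology theory $\Lambda'_*$.

\subsection{Correspondences in $K$-theory}

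Besides Gromov compactness and the implicit function theorem, we need one result about holomorphic curves.

\begin{thm}[\cite{AMS}, {\cite[\S 4]{AMS2}}, \cite{HS}]\label{thm:chart}
Let $N$ be a closed symplectic manifold, $J$ a tame almost complex structure, and $\beta\in H_2(N;\Z)$. There are a compact Lie group $\Gamma$, a smooth $\Gamma$-manifold $\cT$ with finite stabilizers, a complex $\Gamma$-vector bundle $E\to\cT$, and a continuous equivariant section $\mathfrak{s}$ of $E$, such that
\begin{equation}
\Mbar_{0,2}(N,J,\beta)\cong \mathfrak{s}^{-1}(0)/\Gamma .
\end{equation}
The orbifold $\cT/\Gamma$ is even-dimensional and stably complex. Near a regular embedded sphere, it is a manifold and $\mathfrak{s}$ is topologically transverse to zero.
\end{thm}

The next lemma is a local form of the $K$-theoretic virtual class of \cite{AMS2}.

\begin{lemma}\label{lem:kernel}
Let $Z\subset \Mbar_{0,2}(N,J,\beta)$ be open and let $\ev:Z\to W$ be a proper map to an almost complex manifold. There is a class $\kappa\in K^0(W)$ with the following property. Suppose that $W_0\subset W$ is open, that $Z_0=\ev^{-1}(W_0)$ consists of regular embedded spheres, and that $\ev$ embeds $Z_0$ as a submanifold with complex normal bundle. Then $\kappa|_{W_0}=\ev_!(\varepsilon)$ for a class $\varepsilon\in K^0(Z_0)$ of rank $\pm1$.
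\end{lemma}

\begin{proof}
Remove a closed subset of $\cT$ so that the zero locus becomes $Z$. Since $W$ is an absolute neighborhood retract, $\ev$ extends to a proper map on a closed neighborhood $Z'$ of $Z$ in the space $\cT/\Gamma$. The Koszul complex of $\mathfrak{s}$ is exact away from $Z$. Its cap product with the Dirac class of the $\operatorname{spin}^c$ orbifold $\cT/\Gamma$, that is, the Kasparov product over $C_0(\cT)\rtimes\Gamma$, is a class in the locally finite $K$-homology group $K_0^{\mathrm{lf}}(Z')$. This class is compatible with shrinking $Z'$ and with restriction to open sets. Let $\kappa$ be its image in $K_0^{\mathrm{lf}}(W)\cong K^0(W)$.

Over $W_0$, we may shrink $Z'$ until it lies in the manifold locus and maps into a closed tubular neighborhood of $\ev(Z_0)$. Hence $\kappa|_{W_0}$ comes from a class $\varepsilon\in K_0^{\mathrm{lf}}(Z_0)\cong K^0(Z_0)$. Its rank can be computed on a small open set on which $\mathfrak{s}$ is, topologically, a linear projection. There the cap product is a generator of the local $K$-homology of $Z_0$.
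\end{proof}

We will apply this to families of curves in a non-compact manifold. The following variant of the Gromov--Tischler embedding theorem \cite{Tischler} allows us to use Theorem \ref{thm:chart} as it stands.

\begin{lemma}\label{lem:embed}
Let $Q$ be a relatively compact open subset of a symplectic manifold with a tame almost complex structure $J$. Then for some $a$ and some open ball $U\subset\C^a$, the almost complex manifold $(Q\times U,J\oplus i)$ is an open subset of a closed symplectic manifold $N$ with a tame almost complex structure.
\end{lemma}

\begin{proof}
Work on a compact manifold with boundary $\overline Q$ whose interior contains the closure of $Q$. After perturbing and scaling, the symplectic form is integral and still tames $J$. By the existence of universal connections \cite{NR}, it is the pullback of the Fubini--Study form under a smooth map $\overline Q\to\CP^b$. Choose also an embedding of $\overline Q$ into a Grassmannian $\mathrm{Gr}$ which pulls the tautological bundle $S$ back to $(T\overline Q,J)$. Give $N_0=\CP^b\times \mathrm{Gr}$ a product K\"ahler form with small second factor. Its restriction to $\overline Q$ tames $J$, so $\overline Q$ is a symplectic submanifold of $N_0$.

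Choose a complex vector bundle $E$ on $N_0$ with $TN_0\oplus E\cong S\oplus\C^a$, where $a$ is large. On $N=\mathbb{P}(E\oplus\C)$, the curvature form of $\mathcal{O}(1)$ plus a large multiple of the form on $N_0$ is symplectic. The section $\mathbb{P}(\C)\cong N_0$ is a symplectic submanifold with normal bundle $E$. Hence the symplectic normal bundle of $\overline Q$ in $N$ is stably trivial, and so trivial because $a$ is large. In the corresponding tubular neighborhood, $J\oplus i$ is tame along $\overline Q\times\{0\}$, and therefore nearby. After shrinking the neighborhood it extends to $N$, because tame structures are the sections of a bundle with contractible fibers.
\end{proof}

\subsection{Transport along chains}

We use the standard family of chains of spheres (cf. \cite{Li}),
\begin{equation}
\Sigma_l=\{(\lambda_1,\dots,\lambda_l,z_0,\dots,z_l)\in\C^l\times(\CP^1)^{l+1}\ :\ z_i=\lambda_iz_{i-1}\text{ for }1\le i\le l\},
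\end{equation}
where the equations are read in homogeneous coordinates. This is a smooth variety which is proper over $\C^l$. The fiber over $\lambda$ is a chain of spheres with one node for each vanishing $\lambda_i$. Setting all $z_i=0$, respectively all $z_i=\infty$, gives disjoint sections $\sigma_0$ and $\sigma_\infty$ which avoid the nodes. Scaling the $z_i$ gives an action of $(\C^\times)^{l+1}$ on $\Sigma_l\to\C^l$.

\begin{defn}
A \emph{family of chains} over a space $X$ consists of a principal $(S^1)^{l+1}$-bundle and a continuous section of the associated $\C^l$-bundle. We write $\Sigma_X\to X$ for the resulting family of curves.
\end{defn}

Fix a Hamiltonian fibration $M\to P\to B$ over a connected CW complex with base point $b_0$.

\begin{prop}\label{prop:transport}
Let $\Sigma_X\to X$ be a family of chains over a finite connected complex, whose fiber $\Sigma_{x_0}$ over some point $x_0$ is smooth. Let $f:\Sigma_X\to B$ be a map which sends $\sigma_0(X)$ and $\Sigma_{x_0}$ to $b_0$. Then restriction to the fiber over $x_0$,
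\begin{equation}
\Lambda^*\big((f\circ\sigma_\infty)^*P\big)\to\Lambda^*(M),
\end{equation}
is surjective.
\end{prop}

\begin{proof}
\emph{Step 1: a closed ambient manifold.} The principal bundle is pulled back from $(\CP^b)^{l+1}$ for some $b$. Over that base, the associated bundles with fibers $\Sigma_l$ and $\C^l$ are smooth quasi-projective varieties. Multiply both by an affine space in which $X$ embeds. In this way $X$ becomes a compact subset of a K\"ahler manifold $D$, and $\Sigma_X$ is the restriction of a proper holomorphic family $\Sigma_D\to D$ with K\"ahler total space. After shrinking $D$ around $X$, the map $f$ extends to $\Sigma_D$. We give $Q=f^*P\to\Sigma_D$ the structure of a smooth Hamiltonian fibration, and trivialize it over $\Sigma_{x_0}$.

Choose a closed $2$-form $\tau$ on $Q$ which restricts to $\omega$ on the fibers (see \cite[\S 1.1]{LM}). Choose an almost complex structure $J$ on $Q$ which is $\omega$-tame on the fibers, makes the projection to $\Sigma_D$ holomorphic, and is a product on $\Sigma_{x_0}\times M$. On any compact set, $J$ is tamed by the sum of $\tau$ and a large multiple of the K\"ahler form of $\Sigma_D$. Shrink $D$ again and multiply it by a ball. By Lemma \ref{lem:embed}, we may then assume that $(Q,J)$ is open in a closed symplectic manifold $N$ with tame $J$.

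\emph{Step 2: the correspondence.} Let $\beta\in H_2(Q;\Z)$ be the class of $\Sigma_{x_0}\times\{\mathrm{pt}\}$. Let $Z\subset\Mbar_{0,2}(N,J,\beta)$ be the open set of stable maps which have image in $Q$ and represent $\beta$ in $H_2(Q;\Z)$. The K\"ahler form of $D$ vanishes on $\beta$, so each of these lies over a single point of $D$. As $Q\to D$ is proper, Gromov compactness shows that $Z\to D$ is proper. Hence so is the evaluation map $\ev:Z\to Q\times_DQ$.

Let $W\subset Q\times_DQ$ be the open set of pairs which lie over two distinct smooth points of a chain. It is an almost complex manifold. Lemma \ref{lem:kernel}, applied to $\ev^{-1}(W)\to W$, gives a class $\kappa\in K^0(W)$.

\emph{Step 3: the fiber over $x_0$.} A stable map of class $\beta$ over $x_0$ has degree one over $\Sigma_{x_0}$. Pairing with $\tau$ shows that its projection to $M$ has zero area. So, forgetting marked points, these maps are exactly the spheres $\Sigma_{x_0}\times\{m\}$ for $m\in M$. Along such a sphere, the linearized operator preserves the subbundle $T(\Sigma_{x_0}\times M)\cong\mathcal{O}(2)\oplus\mathcal{O}^n$, and the quotient is holomorphically trivial. The spheres are therefore regular, and the moduli space submerses onto $D$ near them.

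By properness, over a neighborhood of $x_0$ all curves of class $\beta$ are regular embedded spheres, and they foliate $Q$. Over this neighborhood, $\ev$ embeds $\ev^{-1}(W)$ as a submanifold whose normal bundle is the vertical tangent bundle of the second factor $Q$. This submanifold meets the fiber $M\times M$ over $(\sigma_0(x_0),\sigma_\infty(x_0))$ transversely, along the diagonal $\Delta$. We conclude that
\begin{equation}\label{eq:diagonal}
\kappa|_{M\times M}=\Delta_!(\varepsilon),
\end{equation}
where $\varepsilon\in K^0(M)$ has rank $\pm1$ and so is a unit.

Now restrict $\kappa$ to the part of $W$ over $(\sigma_0,\sigma_\infty)(X)$, which is $M\times(f\circ\sigma_\infty)^*P$. Given $a\in\Lambda^*(M)$, integrate $\kappa\cdot a$ over the first factor. By \eqref{eq:diagonal}, the resulting class restricts to $\varepsilon a$ on the fiber over $x_0$.
\end{proof}

\subsection{A space of nodal discs}

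Let $S^1$ act on $LB$ by $(\zeta\cdot\ell)(z)=\ell(\zeta z)$. The constant loops give inclusions
\begin{equation}
\{b_0\}\times BS^1\subset B\times BS^1\subset LB_{hS^1}.
\end{equation}
For a map $\cZ\to LB_{hS^1}$, we write $\cZ^0$ and $\cY$ for its homotopy pullbacks to $\{b_0\}\times BS^1$ and $B\times BS^1$, respectively.

\begin{prop}\label{prop:discs}
There is a map $\cZ\to LB_{hS^1}$ with the following properties.
\begin{enumerate}
\item The fibration $\cZ^0\to BS^1$ has a section, and the inclusion of its fiber is surjective on $\Lambda^*$.
\item The restriction $\Lambda^*(\cY\times_BP)\to\Lambda^*(M)$, to the fiber over a point of this section, is surjective.
\end{enumerate}
\end{prop}

\begin{proof}
For $\lambda\in\C^l$, let $\Delta_\lambda$ be the part of the chain over $\lambda$ on which $|z_l|\le1$. This is a nodal disc containing $\sigma_0$, and $z_l$ parametrizes its boundary. Let $\cD_l$ be the space of pairs $(\lambda,f)$, where $f:\Delta_\lambda\to B$ is continuous and $f(\sigma_0)=b_0$, with the fiberwise compact-open topology.

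Restriction to the boundary is a Serre fibration $\cD_l\to LB$, because the collar $1/2\le|z_l|\le1$ is an annulus independent of $\lambda$. It is equivariant for $(S^1)^{l+1}$, acting on $LB$ through the last factor. So it induces a Serre fibration
\begin{equation}
\cZ_l=(\cD_l)_{h(S^1)^{l+1}}\to LB_{hS^1}.
\end{equation}
Setting $\lambda_{l+1}=1$ and repeating the last circle factor defines a map $\cZ_l\to\cZ_{l+1}$ over $LB_{hS^1}$. Let $\cZ$ be the mapping telescope. Then $\cZ^0$ and $\cY$ are the telescopes of the corresponding subspaces $\cZ^0_l$ and $\cY_l$ of $\cZ_l$.

\emph{Part (1):} The constant disc in $\cD_0$ is fixed by $S^1$ and gives the section. Suppose that $(\lambda,f)\in\cD_l$ sends the boundary to $b_0$, and extend $f$ by $b_0$ to the whole chain over $\lambda$. For $t\in[0,1]$, compose this extension with the map from $\Delta_{(\lambda,t)}$ which forgets $z_{l+1}$. The result is a point of $\cD_{l+1}$ which again sends the boundary to $b_0$, since $|z_l|\ge1$ there.

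This is an equivariant homotopy. At $t=1$ it is the inclusion, and at $t=0$ it lands in the fixed locus of the last circle. Hence $\cZ^0_l\to\cZ^0_{l+1}$ factors, up to homotopy over $BS^1$, through a product fibration. Consequently, a homology class of the fiber which vanishes in $\cZ_l^0$ already vanishes in the fiber of $\cZ^0_{l+1}$. So the fiber inclusion of $\cZ^0$ is injective on $\Lambda'_*$, and we apply \eqref{eq:BC}.

\emph{Part (2):} By \eqref{eq:BC}, it suffices to replace $\cY$ by a finite connected complex $X$ with a map to some $\cY_l$, sending a point $x_0$ to the constant disc with $\lambda=(1,\dots,1)$. Such a map gives a family of chains over $X$, together with maps from their nodal discs to $B$ which are constant on each boundary circle. Extend by these constants to a map $f:\Sigma_X\to B$. Then $f\circ\sigma_\infty$ is the composite $X\to\cY\to B$, and Proposition \ref{prop:transport} applies.
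\end{proof}

\section{Localization on the loop space}\label{sec:loops}

By a \emph{module} we mean a $K$-module spectrum, and we write $X/p^r=X\wedge_K\Lambda$. Multiplication by $p^r$ is null on the $K$-module $\Lambda$, and hence naturally null on $X/p^r$. A \emph{local system} $F$ on a space $Y$ is a functor from the $\infty$-groupoid $Y$ to modules. We write $F_y$ for its fibers and $C_*(Y;F)$ for its homotopy colimit. All group actions are taken in the Borel sense. Thus a $\Gamma$-module is a local system on $B\Gamma$, and an equivariant local system on a $\Gamma$-space $Y$ is a local system on $Y_{h\Gamma}$.

\subsection{Towers}

Let $C_k\subset S^1$ be the subgroup of order $p^k$, and let $q$ denote the tautological character of $S^1$ and of its subgroups. The $p$-th power map is a surjection $C_{k+1}\to C_k$. Put
\begin{equation}
\nu_m=1+q+\dots+q^{p^m-1}.
\end{equation}

\begin{defn}
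A \emph{tower} $X$ is a sequence of $C_k$-modules $X_k$, $k\ge0$, with $C_{k+1}$-equivariant maps $X_k\to X_{k+1}$. We set
\begin{equation}\label{eq:theta}
\Theta(X)=\operatorname*{colim}_k\,(X_k/p^r)^{hC_k},
\end{equation}
where each transition map is $\nu_1$ times the natural map.
\end{defn}

The natural map sends $q$ to $q^p$, so a composite of $m$ transition maps is $\nu_m$ times the natural map. Since $p$ is invertible in $\pi_0K^{tC_k}=\Z(\!(u)\!)/((1+u)^{p^k}-1)$, the norm identifies $(X_k/p^r)^{hC_k}$ with $(X_k/p^r)_{hC_k}$. It follows that $\Theta$ preserves all homotopy colimits.

Towers of spaces are defined in the same way. The basic example is $Y^{C_\bullet}$, which consists of the products $Y^{C_k}=\operatorname{Map}(C_k,Y)$ and the diagonal maps between them.

\begin{lemma}\label{lem:diagonal}
Let $Y$ be a connected pointed space and $X$ a tower. Then $\Theta(X\wedge Y^{C_\bullet})=0$.
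\end{lemma}

\begin{proof}
By exactness we may take $r=1$. The space $Y$ is the realization of a simplicial pointed space whose terms are suspensions, for instance the classifying spaces of the free groups in its Kan loop group. Finite products commute with realization, so we may assume that $Y=S^1\wedge Y'$.

Let $C=C_{k+5}$, and let $D=C_5$ be the kernel of $C\to C_k$. It suffices to show that $\nu_5$ times the diagonal
\begin{equation}\label{eq:five}
K/p\wedge Y^{C_k}\to K/p\wedge Y^{C}
\end{equation}
is null as a map of $C$-modules. The projections give an equivariant stable splitting of $Y^C$ into the smash powers $Y^{\wedge S}$, for the non-empty subsets $S\subset C$. The summands in the orbit of $S$ form the module coinduced from the stabilizer $C_S$. It is therefore enough to treat the component with target $K/p\wedge Y^{\wedge S}$, as a map of $C_S$-modules.

If $C_S$ is a proper subgroup of $D$, then $\nu_5$ is divisible by $p$ in the representation ring $R(C_S)$, and we are done. Otherwise $C_S\supset D$. In this case the component factors through the diagonal $Y^{\wedge (S/D)}\to Y^{\wedge S}$. Since $Y$ is a suspension, this diagonal has the inclusion $S^0\to S^U$ as a smash factor, for any subrepresentation $U\subset\R^S$ of $C_S$ with $U^D=0$.

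Now $\R^S$ contains the regular representation of $C_S$. For $0\le i\le3$, the characters of $C_S$ of order $|C_S|/p^i$ are non-real and are nontrivial on $D$. Choose one from each conjugate pair, and let $U$ be the sum of the chosen characters. Under the Thom isomorphism, $S^0\to S^U$ becomes multiplication by the Euler class $\prod(1-\chi)$. In $R(C_S)/p=\F_p[u]/(u^{|C_S|})$, a character of order $|C_S|/p^i$ contributes a unit times $u^{p^i}$. The total exponent is
\begin{equation}
\sum_{i=0}^{3}\frac12\cdot\frac{|C_S|}{p^i}\Big(1-\frac1p\Big)\cdot p^i=2\Big(1-\frac1p\Big)|C_S|\ge|C_S|.
\end{equation}
So the Euler class is divisible by $p$, and the component is null.
\end{proof}

A \emph{tower of local systems} on a tower of spaces $Y_\bullet$ consists of $C_k$-equivariant local systems $F_k$ on $Y_k$, with $C_{k+1}$-equivariant maps $F_k\to F_{k+1}|_{Y_k}$. The modules $C_*(Y_k;F_k)$ then form a tower.

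\begin{lemma}\label{lem:twisted}
Let $(Y,y)$ be a simply connected pointed space, and let $F$ be a tower of local systems on $Y^{C_\bullet}$, with tower of fibers $F_y$ at the base points. Then $\Theta(F_y)\to\Theta(C_*(Y^{C_\bullet};F))$ is an equivalence.
\end{lemma}

\begin{proof}
The \v{C}ech nerve of the inclusion of the base point expresses $C_*(Y^{C_\bullet};F)$ as the realization of a simplicial tower whose $m$-th term is $F_y\wedge(((\Omega Y)^m)^{C_\bullet})_+$. The space $(\Omega Y)^m$ is connected. By Lemma \ref{lem:diagonal}, the map from the constant simplicial tower $F_y$ becomes a termwise equivalence after applying $\Theta$.
\end{proof}

For an object $X$ with an $S^1$-action, let $X^{(p)}$ denote the same object with the action composed with the $p$-th power map. The power map $\varphi(\ell)(z)=\ell(z^p)$ is an equivariant map $\varphi:(LY)^{(p)}\to LY$. A \emph{Frobenius structure} on an $S^1$-equivariant local system $G$ on $LY$ is an equivariant map $G^{(p)}\to\varphi^*G$. It makes $C_*(LY;G)$ into a tower, all of whose terms have the same underlying module, and likewise for the fiber of $G$ at a constant loop. The following is our localization theorem.

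\begin{prop}\label{prop:localization}
Let $(Y,y)$ be a $2$-connected pointed space, and let $G$ be an $S^1$-equivariant local system on $LY$ with a Frobenius structure. Then
\begin{equation}
\Theta(G_y)\to\Theta(C_*(LY;G))
\end{equation}
is an equivalence.
\end{prop}

\begin{proof}
Restricting loops to $C_k\subset S^1$ gives equivariant fibrations $LY\to Y^{C_k}$, which intertwine $\varphi$ with the diagonal maps. Their fibers over the base points form the tower $(\Omega Y)^{C_\bullet}$. Taking fiberwise chains with coefficients in $G$ gives a tower of local systems on $Y^{C_\bullet}$, so Lemma \ref{lem:twisted} shows that
\begin{equation}
\Theta\big(C_*((\Omega Y)^{C_\bullet};G)\big)\simeq\Theta(C_*(LY;G)).
\end{equation}
As $\Omega Y$ is simply connected, the same lemma identifies the left side with $\Theta(G_y)$.
\end{proof}

\subsection{Torus actions}

\begin{defn}
Let $\Gamma$ be a torus. A $\Gamma$-module $X$ is \emph{split} if the spectral sequence $H^*(B\Gamma;\pi_*X)\Rightarrow\pi_*X^{h\Gamma}$ degenerates.
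\end{defn}

The spectral sequence is linear over $K^*(B\Gamma)$, so $X$ is split exactly when $\pi_*X^{h\Gamma}\to\pi_*X$ is surjective. In this case, the Milnor sequence shows that the skeletal filtration on $\pi_*X^{h\Gamma}$ is Hausdorff. Products and filtered colimits of split modules are split. We will also use the Gysin sequence, in the form
\begin{equation}\label{eq:gysin}
X^{h\ker\chi}\simeq X^{h\Gamma}/(\chi-1)
\end{equation}
for a nontrivial character $\chi$ of $\Gamma$. Here and below, quotients of spectra are cofibers.

\begin{lemma}\label{lem:regular}
Let $\Gamma=T\times S^1$ be a torus, with $q$ the character of the last factor. Let $X$ be a split $\Gamma$-module which is a reduction modulo $p^r$.
\begin{enumerate}
\item If $d$ is a power of $p$, then $q^d-1$ acts injectively on $\pi_*X^{h\Gamma}$.
\item The intersection of the subgroups $(q^d-1)\pi_*X^{h\Gamma}$ over all powers $d$ of $p$ is zero.
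\item If $\Gamma=S^1$, then each $X^{hC_k}$ is a split $S^1/C_k$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $u=q-1$ acts injectively on the associated graded of $\pi_*X^{h\Gamma}$, hence on the group itself. Modulo $p^r$ we have $(q^d-1)^{p^{r-1}}=u^{dp^{r-1}}$, which gives (1). For $d\ge p^{r-1}$, the element $q^d-1$ is divisible by $u^{d/p^{r-1}}$ modulo $p^r$, which gives (2). By (1) and \eqref{eq:gysin}, the map $\pi_*X^{hS^1}\to\pi_*X^{hC_k}$ is surjective, which gives (3).
\end{proof}

Let $T$ be a torus and $H=T\times S^1$. A homomorphism $\gamma:S^1\to T$ defines an automorphism
\begin{equation}
\sh_\gamma:H\to H,\qquad \sh_\gamma(t,\zeta)=(t\gamma(\zeta),\zeta).
\end{equation}

\begin{lemma}\label{lem:shear}
Let $\cC$ be an $H$-module which is a reduction modulo $p^r$. Suppose that $\cC$ is split as an $S^1$-module and that $\sh_\gamma^*\cC\simeq\cC$ for every $\gamma$. Then $\cC$ is split as an $H$-module, and $\pi_*\cC\to\pi_*\cC_{hT}$ is injective.
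\end{lemma}

\begin{proof}
We argue by induction on $\dim T$. Write $H=H'\times S^1$, where the new circle is a factor of $T$ with character $t$. By induction, $\cC$ is split for $H'$. Put $A=\cC^{hH}$ and $x=t-1$, so that $A/x=\cC^{hH'}$. Consider the connecting maps
\begin{equation}
\delta_j:\pi_*(A/x^j)\to\pi_{*-1}(A/x)
\end{equation}
of the cofiber sequences $A/x\to A/x^{j+1}\to A/x^j$.

Let $d$ be a power of $p$. By \eqref{eq:gysin}, $A_d=A/(t-q^d)$ is the homotopy fixed point module for the subgroup $\{t=q^d\}$. This subgroup is the image of $H'$ under some $\sh_\gamma$, so $\cC$ is split for it. On $\pi_*A_d$ the element $x$ acts as $q^d-1$, which is injective by Lemma \ref{lem:regular}(1). So the connecting maps for $A_d$ vanish. By naturality, the image of $\delta_j$ lies in
\begin{equation}
\ker\big(\pi_*(A/x)\to\pi_*(A_d/x)\big)=(q^d-1)\,\pi_*\cC^{hH'}.
\end{equation}
This holds for every $d$, so $\delta_j=0$ by Lemma \ref{lem:regular}(2). Since $A=\lim_jA/x^j$, the map $\pi_*A\to\pi_*(A/x)$ is surjective. Hence $\cC$ is split for $H$.

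In particular, every class in $\pi_*\cC$ extends over $BT$. Capping such extensions with the fundamental classes of the products of projective spaces in $BT$ shows that all of $H_*(BT;\pi_*\cC)$ consists of permanent cycles. So the spectral sequence for $\pi_*\cC_{hT}$ degenerates, which proves the last claim.
\end{proof}

\subsection{Bases without torsion in $\pi_2$}

\begin{prop}\label{prop:injective}
Let $M\to P\to B$ be a Hamiltonian fibration over a simply connected CW complex for which $\pi_2(B)$ is free abelian of finite rank. Then
\begin{equation}
K_*(M)\otimes\Z/p^r\to K_*(P)\otimes\Z/p^r
\end{equation}
is injective.
\end{prop}

\begin{proof}
Let $V$ be the local system on $B$ with fibers $K\wedge(P_b)_+$, so that $C_*(B;V)=K\wedge P_+$. Let $v\in K_*(M)=\pi_*V_{b_0}$ be nonzero modulo $p^r$. By the universal coefficient theorem, there is a class $a\in\Lambda^*(M)$ with $\langle a,v\rangle\ne0$. We suppress degree shifts.

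\emph{Step 1: a local system on $LB$.} Take $\cZ$ from Proposition \ref{prop:discs}. The $K$-valued cochains on its homotopy fibers form an $S^1$-equivariant local system $F$ on $LB$. By Proposition \ref{prop:discs}(1), the $S^1$-module $F_{b_0}/p^r$ is split, and the section gives an equivariant map $e:F_{b_0}\to K$. By Proposition \ref{prop:discs}(2), the class $a$ extends to $\cY\times_BP$. This extension is adjoint to an $S^1$-equivariant map
\begin{equation}\label{eq:atilde}
\tilde a:V\to(F/p^r)|_B,\qquad\text{with}\quad e(\tilde a(v))=\langle a,v\rangle,
\end{equation}
where $S^1$ acts trivially on $V$.

\emph{Step 2: a Frobenius structure.} The subgroup $C_1$ acts trivially on $(LB)^{(p)}$. We can therefore form the fiberwise homotopy fixed points $\Phi F=(\varphi^*F)^{hC_1}$, an equivariant local system on $LB$ for the group $S^1/C_1\cong S^1$. A Frobenius structure on $G$ is the same as a map $G\to\Phi G$. We take
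\begin{equation}
G=\prod_{i\ge0}\Phi^iF,
\end{equation}
with the Frobenius structure given by the projection onto $\Phi G=\prod_{i\ge1}\Phi^iF$. Over the constant loops, $\Phi^iF=F^{hC_i}$. Because $\tilde a$ is equivariant, it induces a map from $V$ to each factor, and thus a map $V\to(G/p^r)|_B$.

\emph{Step 3: an $H$-module.} Let $T$ be a torus with $\pi_1(T)=\pi_2(B)$, and let $Y\to B$ be the principal $T$-bundle whose total space is $2$-connected. The group $H=T\times S^1$ acts on $LY$ by $((t,\zeta)\ell)(z)=t\ell(\zeta z)$. Pull $G$ back to $LY$ and set
\begin{equation}
\cC=\Theta(C_*(LY;G)).
\end{equation}
The $k$-th term of the colimit \eqref{eq:theta} has an action of $H/C_k$, which we identify with $H$ by $(t,\zeta)\mapsto(t,\zeta^{p^k})$. The transition maps are equivariant, since $q$ is a character of $H$. Thus $\cC$ is an $H$-module.

We check the hypotheses of Lemma \ref{lem:shear}. By Proposition \ref{prop:localization}, we have $\cC\simeq\Theta(G_{b_0})$ as $S^1$-modules. The terms of this colimit are
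\begin{equation}\label{eq:terms}
(G_{b_0}/p^r)^{hC_k}=\prod_{i\ge k}(F_{b_0}/p^r)^{hC_i}.
\end{equation}
They are split by Lemma \ref{lem:regular}(3), so $\cC$ is split as an $S^1$-module.

Next, for $\gamma:S^1\to T$, define $\tau_\gamma:LY\to LY$ by $(\tau_\gamma\ell)(z)=\gamma(z)^{-1}\ell(z)$. This homeomorphism covers the identity of $LB$, is equivariant along $\sh_\gamma$, and satisfies $\varphi\circ\tau_\gamma=\tau_{\gamma^p}\circ\varphi$. The automorphism $\sh_{\gamma^{p^k}}$ fixes $C_k$ and $q$, and induces $\sh_\gamma$ on $H/C_k\cong H$. Applying $\tau_{\gamma^{p^k}}$ to the $k$-th term therefore gives an equivalence $\cC\simeq\sh_\gamma^*\cC$. Lemma \ref{lem:shear} now shows that $\pi_*\cC\to\pi_*\cC_{hT}$ is injective.

\emph{Step 4: conclusion.} The inclusion of the constant loops and the term $k=0$ of the colimit give $T$-equivariant maps
\begin{equation}\label{eq:tochains}
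C_*(Y;V)\to C_*(LY;G)/p^r\to\cC.
\end{equation}
We claim that $v$ has nonzero image in $\pi_*\cC=\pi_*\Theta(G_{b_0})$. Take its image in the $k$-th term \eqref{eq:terms}, project to the factor $i=k$, and apply $e$. The result is $\nu_kh\in R(C_k)/p^r$, where $h$ has rank $\langle a,v\rangle$ by \eqref{eq:atilde}. As $\nu_k$ is the regular representation, $\nu_kh=\langle a,v\rangle\nu_k\ne0$. This holds for all $k$, which proves the claim.

By Step 3, $v$ has nonzero image in $\pi_*\cC_{hT}$, a group killed by $p^r$. By \eqref{eq:tochains}, the map to this group factors through $\pi_*C_*(Y;V)_{hT}=K_*(P)$. So the image of $v$ in $K_*(P)$ is not divisible by $p^r$.
\end{proof}

\section{Splitting over an arbitrary base}\label{sec:splitting}

\subsection{Twisted $K$-theory}

Let $K_p$ be the $p$-completion of $K$. From now on, local systems take values in $K_p$-modules, and $V$ denotes the local system with fibers $K_p\wedge(P_b)_+$. We allow exponents $1\le s\le\infty$, where reduction modulo $p^\infty$ does nothing.

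A class $\alpha\in H^3(B;\Z)$ defines an invertible local system $K^\alpha$ with fiber $K_p$, and $K^\alpha\otimes K^{\alpha'}\simeq K^{\alpha+\alpha'}$. In its Atiyah--Hirzebruch spectral sequence, $d_3(1)=\pm\alpha$ \cite{AS}. We say that $\alpha$ is \emph{$s$-trivial} if $K^\alpha/p^s$ is a constant local system. The $s$-trivial classes form a subgroup, and $K^\alpha/p^s\simeq K^{\alpha'}/p^s$ exactly when $\alpha-\alpha'$ is $s$-trivial. Recall also that for $g$ prime to $p$, the Adams operation $\psi^g$ is an $E_\infty$-automorphism of $K_p$.

\begin{lemma}\label{lem:constant}
Under the hypotheses of Proposition \ref{prop:injective}, the local system $V$ is constant.
\end{lemma}

\begin{proof}
The ring $\Z/p^r$ is self-injective. By Proposition \ref{prop:injective}, every homomorphism $K_j(M)\to\Z/p^r$ therefore extends to $K_j(P)$. The extensions form a compact subset of $\operatorname{Hom}(K_j(P),\Z/p^r)$, so by passing to the inverse limit the same is true of homomorphisms to $\Z_p$. It follows that the map $K_*(M)\to K_*(M)\otimes\Z_p$ extends to $K_*(P)$. As $\pi_*K$ has global dimension one, the extension is induced by a module map $K\wedge P_+\to K_p\wedge M_+$. Its adjoint gives a map from $V$ to a constant local system which is an equivalence on the fiber.
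\end{proof}

Until further notice, $B$ is a finite simply connected complex. Let $\widetilde V$ be the fiber of the augmentation $V\to K_p$.

\begin{lemma}\label{lem:decomposition}
We have $V\simeq K_p\oplus\widetilde V$, and $\widetilde V$ is a finite sum of local systems $\Sigma^\epsilon K^\alpha/p^s$, where $\epsilon\in\{0,1\}$, $1\le s\le\infty$, and $\alpha$ has $p$-power order. For the classes $\alpha$ which occur and their multiples, extension of scalars along $\psi^g$ takes $K^\alpha$ to $K^{g\alpha}$.
\end{lemma}

\begin{proof}
Choose a projection of $\pi_2(B)$ onto its torsion subgroup $A$, and let $f:B'\to B$ be the homotopy fiber of the resulting map $B\to K(A,2)$. Then $f$ has fiber $BA$, and Lemma \ref{lem:constant} applies to $B'$.

A character $\chi:A\to\Q/\Z$ of $p$-power order gives a class $\alpha_\chi\in H^3(B;\Z)$ by the Bockstein, together with a trivialization of $f^*\alpha_\chi$. This defines a map $K^{\alpha_\chi}\to f_*K_p$. With suitable sign conventions, on the fiber it is the class of the line bundle $\chi$ on $BA$. These line bundles form a basis of $K_p^*(BA)$, so
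\begin{equation}\label{eq:pushforward}
f_*K_p\simeq\bigoplus_\chi K^{\alpha_\chi}.
\end{equation}
The operation $\psi^g$ acts semilinearly on $f_*K_p$ and takes $\chi$ to $\chi^g$. Its component from $K^{\alpha_\chi}$ to $K^{g\alpha_\chi}$ is thus a semilinear equivalence.

By \eqref{eq:pushforward}, $V$ is a summand of
\begin{equation}
V\otimes f_*K_p\simeq f_*f^*V\simeq V_{b_0}\otimes f_*K_p.
\end{equation}
The module $V_{b_0}$ is a finite sum of modules $\Sigma^\epsilon K_p/p^s$. So the right side is a finite sum of local systems $\Sigma^\epsilon K^{\alpha_\chi}/p^s$, which are indecomposable because their fibers are. The homotopy category of local systems of finite $K_p$-modules on $B$ is idempotent complete, and its morphism groups are finitely generated over $\Z_p$. The Krull--Schmidt theorem therefore applies, and $V$ and all of its summands are sums of the stated form.

Finally, the augmentation is surjective on $\pi_0$ of the fiber, so the same holds for its restriction to some indecomposable summand. That summand maps to $K_p$ by an equivalence, which splits the augmentation.
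\end{proof}

\subsection{Adams operations}

The dimension of $M$ enters through the next result.

\begin{prop}\label{prop:adams}
Let $\Sigma^\epsilon K^\alpha/p^s$ be one of the summands of $\widetilde V$ in Lemma \ref{lem:decomposition}, and let $g$ be an integer prime to $p$. Then $(g^m-1)\alpha$ is $s$-trivial for some $1\le m\le n$.
\end{prop}

\begin{proof}
The local system $\widetilde V$ is the smash product of $K_p$ with a local system of spectra. So $\psi^g$ induces a semilinear automorphism $\psi$ of $\widetilde V$. For $j\in\{0,1\}$, consider the $\F_p$-vector space
\begin{equation}
U_j=\pi_j(\widetilde V_{b_0}/p)=\widetilde K_j(M;\F_p).
\end{equation}
The graded pieces of its Atiyah--Hirzebruch filtration are subquotients of the groups $H_i(M;\F_p)$ with $1\le i\le2n$ and $i\equiv j \bmod 2$. There are $n$ of these, and $\psi$ acts on each by a scalar. Hence $\psi$ satisfies a monic polynomial of degree $n$ on $U_j$.

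The ring $R=\pi_0\operatorname{End}(\widetilde V)$ is finite over $\Z_p$ and acts on $U_j$. Its simple modules correspond to the isomorphism classes of indecomposable summands of $\widetilde V$. Conjugation by $\psi$ is an automorphism of $R$, and so preserves the Jacobson radical $\mathfrak{r}$. Let $e\in R$ be an idempotent with image $\Sigma^\epsilon K^\alpha/p^s$. By Lemma \ref{lem:decomposition}, the idempotent $e_i=\psi^ie\psi^{-i}$ has image isomorphic to $\Sigma^\epsilon K^{g^i\alpha}/p^s$.

The idempotent $e$ acts nontrivially on some $U_j$, and hence on some layer $L=\mathfrak{r}^aU_j/\mathfrak{r}^{a+1}U_j$. This layer is a semisimple $R$-module on which $\psi$ acts invertibly. Choose $0\ne w\in eL$. Then $\psi^iw$ is a nonzero vector in the isotypic component of $L$ which corresponds to $e_i$. The vectors $w,\psi w,\dots,\psi^nw$ are linearly dependent, so two of them lie in the same isotypic component. Thus $(g^{i'}-g^i)\alpha$ is $s$-trivial for some $0\le i<i'\le n$. As $\alpha$ has $p$-power order, we may divide by $g^i$.
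\end{proof}

\begin{cor}\label{cor:K}
Let $M\to P\to B$ be a Hamiltonian fibration over a finite simply connected complex.
\begin{enumerate}
\item If $p>n+1$, then $V$ is constant.
\item For each $p$, there is an integer $c$ depending only on $n$ and $p$ with the following property. If $\dim B\le2n+1$, then $p^c$ annihilates the cokernel of $K_p^*(P)\to K_p^*(M)$.
\end{enumerate}
\end{cor}

\begin{proof}
\emph{Part (1):} Let $g$ be a primitive root modulo $p$. For $1\le m\le n<p-1$, the integer $g^m-1$ is prime to $p$. By Proposition \ref{prop:adams}, each summand of $\widetilde V$ is constant.

\emph{Part (2):} Taking $g=1+p$ in Proposition \ref{prop:adams}, we find $b=b(n,p)$ such that $p^b\alpha$ is $s$-trivial for every summand. It suffices to construct a map $K^\alpha/p^s\to K_p/p^s$ which is multiplication by $p^c$ on the fiber. The sum of these maps is then a map from $V$ to a constant local system which is $p^c$ on the fiber.

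We use two facts about complexes of dimension at most $2n+1$.
\begin{itemize}
\item There is $c_1=c_1(n,p)$ such that, whenever $p^b\alpha'=0$, some map $K^{\alpha'}\to K_p$ is multiplication by $p^{c_1}$ on the fiber (cf. \cite{AW}). The universal example is a finite skeleton of $K(\Z/p^b,2)$. The claim follows from the twisted Atiyah--Hirzebruch spectral sequence, because $K(\Z/p^b,2)$ has finite cohomology groups in positive degrees.
\item There is $c_2=c_2(n,p)$ such that $p^{u+c_2}\alpha''$ is $u$-trivial, for all $u\ge1$ and all $\alpha''$ of $p$-power order. Indeed, $S^3\to K(\Z,3)$ is a rational equivalence, so on a finite skeleton of $K(\Z,3)$ a fixed nonzero multiple of the universal class is pulled back from $S^3$. On $S^3$, the class $p^u$ is $u$-trivial, since its clutching map is divisible by $p^u$.
\end{itemize}

Put $c=b+c_1+c_2$. Since $p^b\alpha$ is $s$-trivial, the differential $d_3$ shows that $p^b\alpha$ vanishes in $H^3(B;\Z_p/p^s)$. If $s=\infty$, the first fact applies directly. If $s\le b+c_2$, we use the zero map. Otherwise, write $p^b\alpha=p^s\alpha''$, so that $\alpha=\alpha'+p^{s-b}\alpha''$ with $p^b\alpha'=0$. Set $u=s-b-c_2$. Up to a unit, the required map is the composite
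\begin{equation}
K^\alpha/p^s\to K^\alpha/p^u\simeq K^{\alpha'}/p^u\xrightarrow{\ p^{c_1}\ }K_p/p^u\xrightarrow{\ p^{s-u}\ }K_p/p^s. \qedhere
\end{equation}
\end{proof}

\subsection{Proof of the theorems}

For $i\ge1$, let $\mathbf{s}_i:\widetilde K^0(Y)\to\widetilde{MU}{}^{2i}(Y)$ be the $i$-th Newton polynomial in the Conner--Floyd Chern classes. This operation is natural and additive. Write $\bar{\mathbf{s}}_i$ for its image in integral cohomology, which is $i!\operatorname{ch}_i$ rationally. If $a$ is trivial on the $(2i-1)$-skeleton and has leading term $y\in H^{2i}(Y;\Z)$, then
\begin{equation}\label{eq:newton}
\bar{\mathbf{s}}_i(a)=\pm\, i!\,y .
\end{equation}
This can be checked on the $(2i-1)$-connected cover of $BU$, where $H^{2i}=\Z$. Our use of these classes is an elementary case of Wilson's splitting theorem \cite{Wilson}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The space $B\Ham(M,\omega)$ is simply connected, so the fibration is pulled back from the quotient of $B$ by its $1$-skeleton. The maps and classes constructed below can be pulled back, so we may assume that $B$ is simply connected.

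\emph{Part (1):} Fix $p>n+1$. We first claim that every class $y\in H^j(M;\Z_p/p^s)$ is the image of a class in $(MU_p/p^s)^j(P)$. This is clear for $j=0$. For $1\le j\le2n$, choose $m\in\{1,2\}$ so that $j+m+1=2i$ is even. Then $i\le n+1<p$. Let $S=S^m\cup_{p^s}e^{m+1}$, or $S=S^{m+1}$ if $s=\infty$. For a spectrum $E$ and a space $Y$, there is a natural identification
\begin{equation}
(E/p^s)^j(Y)=\widetilde E^{2i}(Y_+\wedge S).
\end{equation}
The differentials in the $p$-local Atiyah--Hirzebruch spectral sequence for $K$ have length at least $2p-1>2n+1$, so they vanish for $M_+\wedge S$. Hence $y$ is the leading term of a class $a\in\widetilde K^0(M_+\wedge S)\otimes\Z_p$. By Corollary \ref{cor:K}(1), $a$ extends to a class $a'$ on $P_+\wedge S$. By \eqref{eq:newton}, the class $\pm\mathbf{s}_i(a')/i!$ proves the claim.

Choose classes $y_\mu\in H^{j_\mu}(M;\Z_p/p^{s_\mu})$ which define a quasi-isomorphism from the $\Z_p$-chains of $M$ to a sum of shifted cyclic modules. Their lifts define a map of $MU_p$-modules
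\begin{equation}
MU_p\wedge P_+\to\bigoplus_\mu\Sigma^{j_\mu}MU_p/p^{s_\mu}.
\end{equation}
Its restriction to $MU_p\wedge M_+$ becomes an equivalence after base change to $H\Z_p$. Both modules are connective, so the restriction is an equivalence. Thus $MU_p\wedge M_+\to MU_p\wedge P_+$ has an $MU_p$-linear retraction.

Now consider the restriction map on stable homotopy classes
\begin{equation}
[P_+,MU\wedge M_+]\to[M_+,MU\wedge M_+].
\end{equation}
Both groups are finitely generated. We have shown that the unit map lies in the image after tensoring with $\Z_p$, for every $p>n+1$. It therefore lies in the image after inverting $(n+1)!$. Writing $MU'=MU[1/(n+1)!]$, we obtain a stable map $\rho:P_+\to MU'\wedge M_+$ which restricts to the unit on $M_+$.

Combining $\rho$ with the diagonal of $P$ and the projection to $B$ gives a stable map
\begin{equation}
P_+\to MU'\wedge(M\times B)_+,
\end{equation}
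which is compatible with restriction to subcomplexes of $B$. The complex orientation gives a ring map $MU'\to\E$, so we obtain an $\E^*(B)$-linear map $\E^*(M\times B)\to\E^*(P)$ and a map of Leray spectral sequences. These restrict to the identity on the fiber. So the map is an isomorphism on the $E_2$-pages, and hence on the later pages and on the abutments.

\emph{Part (2):} The groups $H^j(P;\Z)$ with $j\le2n$ depend only on the $(2n+1)$-skeleton of $B$, so we may assume that $\dim B\le2n+1$. By Corollary \ref{cor:K}, a positive integer $t_1(n)$ annihilates the cokernel of $K^*(P)\to K^*(M)$.

There is also a positive integer $t_2(n)$ with the following property: for every complex $Y$ of dimension at most $2n+1$ and every $y\in H^{2i}(Y;\Z)$ with $1\le i\le n$, the class $t_2(n)y$ lies in the image of $\bar{\mathbf{s}}_i$. Indeed, the universal examples are finite skeleta of $K(\Z,2i)$, on which the Chern character is a rational isomorphism.

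Apply this to $Y=M$ and $Y=\Sigma M$, and extend $t_1(n)$ times the resulting $K$-theory classes to $P$ and $\Sigma P$. Naturality of $\bar{\mathbf{s}}_i$ shows that $t_1(n)t_2(n)$ annihilates the cokernel of $H^*(P;\Z)\to H^*(M;\Z)$. By Part (1), this cokernel vanishes after inverting $(n+1)!$. So we may take $t(n)$ to be the part of $t_1(n)t_2(n)$ which is supported on the primes $p\le n+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:field}]
We may assume that $B$ is connected. By Theorem \ref{thm:main}(1), $H_*(M;\mathbf{k})$ injects into the homology of the restriction of $P$ to every finite connected subcomplex containing $b_0$. It therefore injects into $H_*(P;\mathbf{k})$. Dually, $H^*(P;\mathbf{k})\to H^*(M;\mathbf{k})$ is surjective, and the Leray--Hirsch theorem applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
The Borel construction is a Hamiltonian fibration over $BG$, which has a model with finite skeleta. Any nonzero differential would be visible over one of these skeleta. There the spectral sequence agrees with that of a product by Theorem \ref{thm:main}(1), and so degenerates. For $G\cong(\Z/p)^k$, the equality of dimensions follows from degeneration by Borel's localization theorem \cite{Borel}.
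\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:deligne}]
A relatively ample line bundle makes $P\to B$ into a symplectic fibration whose fiberwise symplectic class extends to $P$. Over a simply connected base, such a fibration is Hamiltonian \cite[\S 2.1]{LM}. A complex variety has the homotopy type of a finite complex, so Theorem \ref{thm:main}(1) applies.
\end{proof}

\end{document}
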